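\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2cm]{geometry}
\setlist{topsep=3pt,partopsep=0pt,itemsep=1pt,parsep=0pt}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Claim}{Claim}[section]
\newtheorem{Definition}{Definition}[section]

\newcommand{\gs}[1]{\genfrac{[}{]}{0pt}{}{#1}{1}_{q}}
\newcommand{\f}{\mathbb{F}}
\newcommand{\pg}{\operatorname{PG}}
\newcommand{\e}{\mathrm{E}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The chromatic index of finite projective spaces of odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The chromatic index $\chi'(\pg(n,q))$ is the smallest number of classes of pairwise disjoint lines into which the lines of $\pg(n,q)$ can be divided. Xu and Feng proved that it equals $(q^n-1)/(q-1)$ for odd $n$ and $q\in\{3,4,8,16\}$. They applied a recursion to four families of spreads of $\pg(3,q)$, each found by a separate search. We observe that the recursion needs less than these families provide, and that what it needs can be written down from the lines of the affine plane over $\f_q$. This gives a short, computer-free proof that works for every prime power $q$. In particular, $\pg(n,q)$ has a parallelism whenever $n$ is odd.
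\end{abstract}

\section{Introduction}

A {\em Steiner system} $S(2,k,v)$ consists of $v$ points and a family of $k$-sets of points, called {\em blocks}, with exactly one block through any two points. A {\em coloring} of a set of blocks gives different colors to blocks that meet. The {\em chromatic index} $\chi'$ of the system is the smallest number of colors in a coloring of all its blocks. The Erd\H{o}s--Faber--Lov\'asz conjecture predicts that $\chi'\leq v$, and Kang, Kelly, K\"uhn, Methuku and Osthus \cite{kkkmo} proved this for large $v$.

Let $q$ be a prime power. The {\em points} and {\em lines} of $\pg(n,q)$ are the subspaces of dimensions $1$ and $2$ in an $(n+1)$-dimensional vector space over $\f_q$. They form an $S(2,q+1,\gs{n+1})$, where $\gs{n}=(q^n-1)/(q-1)$. Two subspaces {\em meet} if they share a nonzero vector, and are {\em disjoint} otherwise. A {\em partial spread} is a set of pairwise disjoint lines, a {\em spread} is a partial spread covering every point, and a {\em parallelism} is a partition of the set of lines into spreads.

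Every point lies on $r=\gs{n}$ lines, so at least $r$ colors are needed. If only $r$ are used, then every color appears at every point, and the color classes are spreads. For even $n\geq4$ more can be said, although our main theorem does not need it. Beutelspacher \cite{b75} showed that a partial spread then leaves at least $q^2$ of the $v=qr+1$ points uncovered. Counting incidences gives $\chi'\geq rv/(v-q^2)>r+q$. We record these bounds.

\begin{Lemma}\label{lem:lower}
We have $\chi'(\pg(n,q))\geq\gs{n}$, with equality if and only if $\pg(n,q)$ has a parallelism. If $n\geq4$ is even, then $\chi'(\pg(n,q))\geq\gs{n}+q+1$.
\end{Lemma}

Parallelisms of $\pg(3,q)$ were constructed by Denniston \cite{d72} and by Beutelspacher \cite{b74}, who went on to treat all dimensions of the form $2^m-1$. For $q=2$, all odd dimensions were settled by Zaitsev, Zinoviev and Semakov \cite{zzs} and by Baker \cite{b76}.

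\begin{Theorem}[\cite{b76,b74,d72,zzs}]\label{thm:known}
$\pg(n,q)$ has a parallelism if $n=2^m-1$ for some $m\geq1$, or if $q=2$ and $n$ is odd.
\end{Theorem}

Meszka \cite{m13} determined $\chi'(\pg(n,2))$ for even $n$ by a recursion from dimension $n$ to dimension $n+2$. Xu and Feng \cite{xf} extended this recursion to every $q$ for which $\pg(3,q)$ has what they call Property E. They verified the property in four new cases by searching for suitable spreads, and so obtained the following.

\begin{Theorem}[\cite{xf}]\label{thm:xf}
If $q\in\{3,4,8,16\}$ and $n\geq3$ is odd, then $\chi'(\pg(n,q))=\gs{n}$.
\end{Theorem}

This paper gives a simpler proof of Theorem \ref{thm:xf}. Property E asks for spreads that cover certain lines $q$ times, but the recursion uses each of these spreads a multiple of $q$ times. It is therefore enough to cover the lines $q^2$ times with $q$ times as many spreads. In Section \ref{sec:2} one explicit construction achieves this, and it replaces all four searches. The weaker requirement and the construction are our contribution. Section \ref{sec:3} carries out the recursion of Meszka, Xu and Feng, with a full proof in terms of a linear projection. No restriction on $q$ arises.

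\begin{Theorem}\label{thm:main}
For every prime power $q$ and every odd integer $n\geq3$, $\chi'(\pg(n,q))=\gs{n}$. Equivalently, $\pg(n,q)$ has a parallelism.
\end{Theorem}

For $q>2$, and hence for Theorem \ref{thm:xf}, the proof uses only linear algebra over finite fields. For $q=2$ we also quote the existence of a parallelism of $\pg(3,2)$. The existence of parallelisms for all $q$ and all odd $n$ is described as a long-standing open question by Heering and Taranchuk \cite{ht}.\footnote{Parallelisms are also among the keywords of the recent preprint \cite{cflxyz} on $q$-analogs of Steiner triple systems. We have not seen its full text and cannot say whether there is any overlap.}

\section{Property $\e'$ of $\pg(3,q)$}\label{sec:2}

Property E of \cite{xf} asks for a spread $P$ and, for each line of $P$, for $q+1$ spreads sharing just that line with $P$, such that every line outside $P$ is covered exactly $q$ times. Taking each of these spreads $q$ times shows that it implies the following property. A {\em list} may have repeated entries, and these are counted separately.

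\begin{Definition}\label{def:E}
We say that $\pg(3,q)$ has {\em Property $\e'$} if there are a spread $P$ and, for each $\ell\in P$, a list $\cS_\ell$ of $q^2+q$ spreads containing $\ell$, such that every line outside $P$ lies in at least $q^2$ of the entries of these lists taken together.
\end{Definition}

There are $(q^2+1)(q^2+q)$ entries and equally many lines outside $P$, and each entry contains at most $q^2$ of these lines. So every line outside $P$ occurs exactly $q^2$ times, and $\ell$ is the only line of $P$ in an entry of $\cS_\ell$.

Put $K=\f_{q^2}$, and represent $\pg(3,q)$ by the $\f_q$-space $W=K\times K$. The $q^4$ maps
$$f_{m,b}(x)=mx+bx^q\qquad(m,b\in K)$$
are distinct, so they are all the $\f_q$-linear maps from $K$ to $K$. Sorting the lines of $W$ by their intersection with $\{0\}\times K$, we find three kinds:
\begin{itemize}
\item the line $\infty=\{0\}\times K$;
\item the lines $\langle(x,y),(0,z)\rangle$ with $x,z\neq0$, which meet $\infty$ in a point;
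\item the graphs $L(m,b)=\{(x,f_{m,b}(x)):x\in K\}$, which are disjoint from $\infty$.
\end{itemize}
For each $b\in K$, the set
$$P_b=\{\infty\}\cup\{L(m,b):m\in K\}$$
is a spread, since $y=mx+bx^q$ has a unique solution $m$ when $x\neq0$.

Our other spreads are the classical Hall spreads, obtained by replacing a regulus with its opposite. The next lemma describes them in coordinates.

\begin{Lemma}\label{lem:switch}
Let $U$ be a $2$-dimensional $\f_q$-space of linear maps $K\to K$ whose nonzero members are invertible. Let $0\neq g\in U$, and let $f:K\to K$ be any $\f_q$-linear map. Then the graphs of the maps $f+h$ with $h\in U\setminus\f_qg$, together with the lines
$$M_x=\langle(x,f(x)),(0,g(x))\rangle\qquad(x\in K^*),$$
form a spread $H(U,f,g)$. It depends only on $U$ and the set $f+\f_qg$.
\end{Lemma}

\begin{proof}
Since $M_x$ depends only on $\f_qx$, we have at most $(q^2-q)+(q+1)=q^2+1$ lines. It therefore suffices to cover every vector $(x,y)$. The vectors with $x=0$ are covered because $g$ is onto. If $x\neq0$, then $h\mapsto h(x)$ is an injection, hence a bijection, from $U$ to $K$. So $y=f(x)+h(x)$ for some $h\in U$. Then $(x,y)$ lies on $M_x$ if $h\in\f_qg$, and on one of the chosen graphs otherwise. Finally, the set of lines is unchanged if we scale $g$ or add a multiple of $g$ to $f$.
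\end{proof}

An {\em affine line} of $K$ is a set $a+\f_qu$ with $a\in K$ and $u\in K^*$, and its {\em direction} is $\f_qu$. There are $q+1$ directions. Each has $q$ affine lines, exactly one of which contains $0$.

\begin{Lemma}\label{lem:E}
$\pg(3,q)$ has Property $\e'$ for every prime power $q$.
\end{Lemma}

\begin{proof}
Choose affine lines $\lambda_0,\ldots,\lambda_q$ missing $0$, one in each direction. Let $\Lambda$ be the list of all $q^2-1$ affine lines missing $0$, followed by a second copy of each $\lambda_i$. Thus $\Lambda$ has $q^2+q$ entries, $q$ in each direction.

For $m\in K$ and $\lambda=a+\f_qu$ in $\Lambda$, apply Lemma \ref{lem:switch} with $U=\{f_{0,b}:b\in K\}$, $f=f_{m,a}$ and $g=f_{0,u}$. This gives the spread
$$S(m,\lambda)=\{L(m,b):b\notin\lambda\}\ \cup\ \{\langle(x,mx+ax^q),(0,ux^q)\rangle:x\in K^*\},$$
which contains $L(m,0)$ because $0\notin\lambda$. Take $P=P_0$ and
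$$\cS_{L(m,0)}=\big(S(m,\lambda):\lambda\in\Lambda\big),\qquad \cS_\infty=\big(P_b:0\leq i\leq q,\ b\in\lambda_i\big).$$
Each list has $q^2+q$ entries. We count the occurrences of a line outside $P$.

Consider first $\langle(x,y),(0,z)\rangle$ with $x,z\neq0$. There are $q$ entries $\lambda=a+\f_qu$ of $\Lambda$ with $\f_qux^q=\f_qz$. For each of them, $q$ values of $m$ satisfy $mx+ax^q\in y+\f_qz$. This gives $q^2$ entries $S(m,\lambda)$ containing the line.

Now consider $L(m,b)$ with $b\neq0$. Exactly $q$ of the first $q^2-1$ entries of $\Lambda$ contain $b$, and the others give $q^2-1-q$ occurrences. Each $i\in\{0,\ldots,q\}$ gives one more. Indeed, if $b\notin\lambda_i$, the line lies in the second copy of $S(m,\lambda_i)$, and if $b\in\lambda_i$, it lies in the entry $P_b$ of $\cS_\infty$ indexed by $(i,b)$. The total is $(q^2-1-q)+(q+1)=q^2$.
\end{proof}

\section{The chromatic index of $\pg(n,q)$}\label{sec:3}

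Fix $q$. The induction carries an extra condition, which corresponds to property R in \cite{xf}.

\begin{Definition}\label{def:good}
Let $n\geq3$, and let $Y$ be a subspace of codimension $2$ in $\pg(n,q)$. The pair $(n,c)$ is {\em good} if
\begin{enumerate}
\item[$(1)$] $\chi'(\pg(n,q))\leq c$, and
\item[$(2)$] the lines not contained in $Y$ can be colored with $c$ colors so that at most $q^{n-2}(q+1)$ colors appear on lines meeting $Y$.
\end{enumerate}
\end{Definition}

The choice of $Y$ does not matter, as any two choices are related by a linear automorphism. We start the induction with a parallelism of $\pg(3,q)$. Theorem \ref{thm:known} supplies one, but Lemma \ref{lem:switch} also gives a quick construction. It is of the known type consisting of one Desarguesian spread and $q^2+q$ Hall spreads; see \cite{b74,d72,ps}.

\begin{Lemma}\label{lem:base}
The pair $(3,q^2+q+1)$ is good.
\end{Lemma}

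\begin{proof}
Here $Y$ is a line, and in a coloring of all lines its color appears on no other line meeting it. So (2) follows from (1). For $q=2$, condition (1) holds because $\pg(3,2)$ has a parallelism \cite{b76}.

Let $q>2$ and $\omega\in K\setminus\f_q$. There are $(q^2-q)/2>1$ monic irreducible quadratics over $\f_q$, so we can choose one, $X^2-sX-t$, that does not vanish at $\omega$. Define an $\f_q$-linear map $\varphi=f_{m_0,b_0}$ by $\varphi(1)=\omega$ and $\varphi(\omega)=s\omega+t$. Its characteristic polynomial is $X^2-sX-t$, so it has no eigenvalue in $\f_q$. Also $b_0\neq0$, because $\varphi(\omega)\neq\omega\varphi(1)$.

For $u\in K^*$, the $\f_q$-span $U_u$ of $f_{u,0}$ and $u\varphi$ therefore satisfies the hypothesis of Lemma \ref{lem:switch}. The spread $T(m,u)=H(U_u,f_{m,0},f_{u,0})$ depends only on the affine line $m+\f_qu$, so there are at most $q^2+q$ such spreads. The line $\langle(x,y),(0,z)\rangle$ with $x,z\neq0$ lies in $T(y/x,z/x)$. If $b\neq0$ and $u=b/b_0$, then $f_{m,b}=f_{m-um_0,0}+u\varphi$, so $L(m,b)$ lies in $T(m-um_0,u)$. The remaining lines form $P_0$. Hence $q^2+q+1$ spreads cover all lines, which proves (1).
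\end{proof}

The next theorem is the recursion of \cite[Lemma 5]{m13} and \cite[Theorem 3.1]{xf}, with Lemma \ref{lem:E} in place of the assumption of Property E.

\begin{Theorem}\label{thm:step}
If $n\geq3$ and $(n,c)$ is good, then $(n+2,\,c+q^n(q+1))$ is good.
\end{Theorem}

\begin{proof}
Represent $\pg(n+2,q)$ by $V=W\oplus Y$, where $Y=\f_{q^{n-1}}$. Take $P$ and the lists $\cS_\ell$ from Lemma \ref{lem:E}. For $\ell\in P$, the subspace $V_\ell=\ell\oplus Y$ is a $\pg(n,q)$ in which $Y$ has codimension $2$. Any two of the $V_\ell$ intersect exactly in $Y$. Put $k=q^{n-2}(q+1)$, and note that $c\geq\gs{n}\geq k$.

\medskip
\noindent\underline{Lifting the spreads of $W$.} Call a line of $V$ a {\em lift} of a line $L$ of $W$ if the projection $V\to W$ maps it onto $L$. Every line of $V$ that lies in no $V_\ell$ is a lift of a line outside $P$. The projection is injective on each lift. Hence lifts of disjoint lines are disjoint, and a lift of a line disjoint from $\ell$ is disjoint from $V_\ell$.

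\begin{Claim}\label{cl:lift}
The lifts of a line $L$ of $W$ can be partitioned into $q^{n-1}$ partial spreads.
\end{Claim}

To see this, let $L=\langle w_1,w_2\rangle$ and fix $\theta\in\f_{q^{n-1}}\setminus\f_q$, which exists because $n\geq3$. Each lift can be written uniquely as $\langle w_1+y,\ w_2+\theta y+z\rangle$ with $y,z\in Y$. Its nonzero vectors are
$$sw_1+tw_2+(s+t\theta)y+tz,\qquad (s,t)\in\f_q^2\setminus\{(0,0)\}.$$
For fixed $z$, such a vector determines $s$ and $t$, and then $y$, since $s+t\theta\neq0$. So the lifts with a given $z$ are pairwise disjoint. This proves the claim.

Now repeat every list $\cS_\ell$ exactly $q^{n-3}$ times, and delete $\ell$ from each of its entries. Each list then has $k$ entries, and each line $L\notin P$ occurs $q^{n-1}$ times in all. Replace these occurrences of $L$ by the $q^{n-1}$ partial spreads of Claim \ref{cl:lift}, using each once. For every $\ell\in P$ we obtain $k$ partial spreads $R_{\ell,1},\ldots,R_{\ell,k}$ of $V$ whose lines are disjoint from $V_\ell$. Every line lying in none of the subspaces $V_\ell$ belongs to exactly one of these $(q^2+1)k$ partial spreads.

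\medskip
\noindent\underline{Assigning the colors.} Take pairwise disjoint sets of colors $C_\ell$ of size $k$, one for each $\ell\in P$, and a further set $C^*$ of $c-k$ colors. There are $c+q^2k=c+q^n(q+1)$ colors in all.

Step 1. Using condition (1), color all lines of $V_\infty$ from $C_\infty\cup C^*$.

Step 2. For each $\ell\neq\infty$, use condition (2) to color the lines of $V_\ell$ not contained in $Y$ from $C_\ell\cup C^*$, in such a way that those meeting $Y$ receive colors from $C_\ell$.

Step 3. For all $\ell\in P$ and $1\leq j\leq k$, give the lines of $R_{\ell,j}$ the $j$th color of $C_\ell$.

\medskip
\noindent\underline{Verifying the two conditions.} Every line has received one color. The class of the $j$th color of $C_\ell$ consists of a partial spread inside $V_\ell$ together with $R_{\ell,j}$, which avoids $V_\ell$. The class of a color in $C^*$ consists of one partial spread in each $V_\ell$. These subspaces intersect only in $Y$, and only the partial spread in $V_\infty$ can meet $Y$. Thus every color class is a partial spread, and (1) holds for $V$.

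The same description shows that a line with a color in $C_\infty\cup C^*$ is either contained in $V_\infty$ or disjoint from it. There are $q^2k=q^n(q+1)$ other colors, so (2) holds for $V$ and its subspace $V_\infty$ of codimension $2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
We have $\gs{3}=q^2+q+1$ and $\gs{n+2}=\gs{n}+q^n(q+1)$. By Lemma \ref{lem:base} and Theorem \ref{thm:step}, the pair $(n,\gs{n})$ is good for every odd $n\geq3$. Hence $\chi'(\pg(n,q))\leq\gs{n}$, and the first part of Lemma \ref{lem:lower} completes the proof.
\end{proof}

Theorem \ref{thm:step} does not depend on the parity of $n$. With the second part of Lemma \ref{lem:lower}, it gives the conditional result \cite[Theorem 3.1(2)]{xf} without the assumption of Property E: if $(4,\gs{4}+q+1)$ is good, then $\chi'(\pg(n,q))=\gs{n}+q+1$ for every even $n\geq4$.

\section{Concluding remarks}

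Xu and Feng asked whether $\pg(3,q)$ has Property E for every $q$. Lemma \ref{lem:E} does not answer this, since we have not shown that its lists split into $q$ families with Property E. Theorem \ref{thm:main} does establish the consequence that motivated the question.

In even dimensions, the lower bound of Lemma \ref{lem:lower} is attained for $q=2$ \cite{m13}, and it is conjectured in \cite{xf} to be attained for every $q$. To prove this conjecture it would now suffice to show that $(4,\gs{4}+q+1)$ is good, which is a statement about $\pg(4,q)$ alone. The induction cannot be started from $\pg(2,q)$, because Claim \ref{cl:lift} needs an element of $\f_{q^{n-1}}$ outside $\f_q$.

\begin{thebibliography}{99}

\bibitem{b76} R. D. Baker, Partitioning the planes of $AG_{2m}(2)$ into $2$-designs, Discrete Math. 15 (1976), 205--211.

\bibitem{b74} A. Beutelspacher, On parallelisms in finite projective spaces, Geom. Dedicata 3 (1974), 35--40.

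\bibitem{b75} A. Beutelspacher, Partial spreads in finite projective spaces and partial designs, Math. Z. 145 (1975), 211--229.

\bibitem{cflxyz} F. Cui, T. Feng, H. Liu, L. Xu, S. Yu and B. Zhao, Existence of $q$-analogs of Steiner triple systems, arXiv:2612.48301.

\bibitem{d72} R. H. F. Denniston, Some packings of projective spaces, Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Natur. (8) 52 (1972), 36--40.

\bibitem{ht} P. Heering and V. Taranchuk, Line-parallelisms of $\pg(n,2)$ from Preparata-like codes, arXiv:2508.19901.

\bibitem{kkkmo} D. Y. Kang, T. Kelly, D. K\"uhn, A. Methuku and D. Osthus, A proof of the Erd\H{o}s--Faber--Lov\'asz conjecture, Ann. of Math. 198 (2023), 537--618.

\bibitem{m13} M. Meszka, The chromatic index of projective triple systems, J. Combin. Des. 21 (2013), 531--540.

\bibitem{ps} F. Pavese and P. Santonastaso, On line-parallelisms of $\pg(3,q)$, arXiv:2506.16271.

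\bibitem{xf} L. Xu and T. Feng, The chromatic index of finite projective spaces, J. Combin. Des. 31 (2023); arXiv:2206.00900.

\bibitem{zzs} G. V. Zaitsev, V. A. Zinoviev and N. V. Semakov, Interrelation of Preparata and Hamming codes and extension of Hamming codes to new double-error-correcting codes, in: Proc. Second International Symposium on Information Theory, Akad\'emiai Kiad\'o, Budapest, 1973, 257--263.

\end{thebibliography}

\end{document}
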